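\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\capa}{\operatorname{Cap}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Approximation by solutions of elliptic equations]{Uniform approximation by solutions of elliptic equations of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study approximation on compact subsets of $\R^N$ by solutions of a homogeneous elliptic equation of order $r$, in the uniform norm and in the $C^m$ norms with $m<r$. We characterize the approximable functions by capacities indexed by polynomials. This extends Vitushkin's theorem to all orders and dimensions. For $N\geq3$ the degree of the polynomials involved is optimal.
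\end{abstract}

\maketitle

\section{Introduction}

This paper is about approximation, on an arbitrary compact set, by solutions of an elliptic equation. The model is Vitushkin's theorem on rational approximation \cite{Vi}. Our aim is to extend it to equations of order greater than two in three or more variables, where the problem has remained open. We work in $\R^N$, $N\geq2$, with an operator
$$L=\sum_{|\beta|=r}a_\beta\,\partial^\beta$$
with constant complex coefficients whose symbol has no zeros in $\R^N\setminus\{0\}$. We fix an integer $0\leq m<r$ and put
$$q=r-m,\qquad d=\max(q-2,0).$$
The main case is $m=0$.

Let $X\subset\R^N$ be compact, with interior $X^\circ$ and complement $X^c$. We give $C^m_c(\R^N)$ the norm $\|\nabla^mf\|_\infty$, and denote by $h(X)$ the closure in this space of the functions $g$ such that $Lg=0$ in some neighborhood of $X$. For $m=0$, a cutoff shows that $f\in h(X)$ exactly when $f|_X$ is a uniform limit on $X$ of solutions defined near $X$. Clearly $h(X)$ is contained in
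$$H(X)=\{f\in C^m_c(\R^N): Lf=0\text{ in }X^\circ\}.$$
The approximation problem asks for a description of the functions in $h(X)$, and of the sets $X$ with $h(X)=H(X)$.

Given a set $E$ and an open ball $B$, we call $g\in C^m(2B)$ a \emph{competitor} for $(E,B)$ if $|\nabla^mg|\leq1$ in $2B$ and the support of $Lg$ is a compact subset of $E\cap B$. For a polynomial $p$ we define the capacity
\begin{equation}\label{defcap}
\gamma_L(E,B;p)=\sup\{|\langle Lg,p\rangle| : g\text{ is a competitor for }(E,B)\}.
\end{equation}
For $p=1$ this is a local version of the capacities of Harvey and Polking \cite{HP2}, and of continuous analytic capacity when $L=\bar\partial$. Capacities indexed by polynomials were used by Bagby \cite{Ba} for approximation in Lebesgue spaces of finite exponent.

For $r\leq2$ the problem has been solved, and one capacity is enough. The case $L=\bar\partial$ is Vitushkin's theorem (see also Paramonov \cite{P95}). Keldysh \cite{Ke} and Deny \cite{De} described the sets with $h(X)=H(X)$ for $L=\Delta$, $m=0$. For general operators of second order, the criteria are due to Mazalov \cite{M08,M20,M21} when $m=0$, and to Paramonov and Tolsa \cite{PT} and Paramonov \cite{P21} when $m=1$. Mazalov \cite{M08} also proved that $h(X)=H(X)$ for every $X$ if $N=2$, $m=0$ and the fundamental solution is locally bounded. For $N\geq3$ and $r>2$ he showed in \cite{M12} that the direct analogue of Vitushkin's criterion, which survives for nowhere dense sets, is false in general. To our knowledge, no criterion for uniform approximation valid for all compact sets was available in this range, even for $L=\Delta^2$. We refer to \cite{Ve87} and \cite{MPF} for other norms and for more history.

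Let us go through the contents of the paper. Section \ref{secprel} collects estimates for potentials of measures, and Section \ref{secloc} contains the localization estimates. Section \ref{secgrowth} is the core of the argument. There we adapt the scheme by which Mateu and Prat \cite{MP} prove removability for the fractional heat equation, and which has its roots in \cite{Vi} and \cite{HP}. In that scheme one localizes, obtains a growth estimate for the action of a distribution on admissible functions, and then bounds its total mass by a Hausdorff content. We apply it to the product $u\,Lf$, where $u$ is the potential of a functional annihilating $h(X)$. The gauge of the content now depends on the center of the ball. We estimate it at each point according to which derivative of $u$ dominates at small scales.

The main results are in Section \ref{seccap}. Let $\PP_n$ be the space of polynomials of degree at most $n$, and let $\omega_f$ be the modulus of continuity of $\nabla^mf$. Fix any $\vphi\in C_c^\infty(B(0,1))$ with $\vphi\geq0$ and $\int\vphi=1$, and write $\vphi_B(x)=\vphi((x-a)/\delta)$ for $B=B(a,\delta)$. Theorem \ref{main} says that \emph{$f\in h(X)$ if and only if}
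$$|\langle Lf,\vphi_B\,p\rangle|\leq C\,\omega_f(\delta)\,\gamma_L(X^c,B;p)\qquad\text{for all balls $B$ and all }p\in\PP_d.$$
Theorem \ref{class} says that \emph{$h(X)=H(X)$ if and only if}
$$\gamma_L(\R^N\setminus X^\circ,B;p)\leq C\,\gamma_L(X^c,2B;p)\qquad\text{for all balls $B$ and all }p\in\PP_d.$$
There is no restriction on $L$, $N$ or $X$, and the proofs do not use the known cases. The idea of bringing singular integrals on Lipschitz graphs into this problem is Mazalov's \cite{M08}, who used it in a constructive scheme. Calder\'on--Zygmund estimates and duality appear in related work of Verdera \cite{Ve87,Ve93}.

The last two sections concern $N\geq3$. In Section \ref{secnewton} we show that, for $q\geq2$ and every $L$, one has $h(X)=H(X)$ as soon as $X^c$ has positive upper density for Newtonian capacity at each point of $\partial X$. In Section \ref{secsharp} we show that, for $q\geq3$ and every $L$, both criteria become false if $\PP_d$ is replaced by $\PP_{d-1}$.

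A word on notation. Balls are open, and $tB$ is the ball concentric with $B$ with $t$ times its radius. We write $A\lesssim A'$ if $A\leq CA'$, where $C$ depends only on $L$, $m$ and on auxiliary functions and parameters that have been fixed. We write $A\approx A'$ if also $A'\lesssim A$. In statements about a single point, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $\delta\to0$ and need not be uniform in the point.

\section{Some preliminary estimates on potentials of measures}\label{secprel}

By \cite[Theorem 7.1.20]{Ho}, $L$ has a fundamental solution $\Phi=\Phi^{(0)}+\Phi^{(1)}\log|x|$. Here $\Phi^{(0)}$ is smooth off the origin and homogeneous of degree $r-N$, and $\Phi^{(1)}$ is a homogeneous polynomial of degree $r-N$ (zero if $r<N$). Symmetrizing, we may assume that $\Phi(-x)=(-1)^r\Phi(x)$. We have
\begin{equation}\label{kernel}
|\nabla^i\Phi(x)|\lesssim|x|^{r-N-i}\,(1+|\log|x||),
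\end{equation}
and for $i>r-N$ the logarithm is absent and $\nabla^i\Phi$ is homogeneous. In particular, the derivatives of order less than $r$ are locally integrable, and $\nabla^{r-1}\Phi$ is odd and homogeneous of degree $1-N$. The rescaled kernel
$$\Phi_\delta(x)=\delta^{r-N}\Phi(x/\delta)=\Phi(x)-\Phi^{(1)}(x)\log\delta$$
is also a fundamental solution.

Let $\mu_\alpha$, $|\alpha|=m$, be complex measures with compact support. Put $|\mu|=\sum|\mu_\alpha|$ and
\begin{equation}\label{defu}
u=\sum_{|\alpha|=m}\partial^\alpha\Phi*\mu_\alpha\in L^1_{loc}(\R^N).
\end{equation}
Let $\sigma$ be the sum of $|\mu|$ and Lebesgue measure on the $1$-neighborhood $U$ of $X$. Choose $\rho\in C_c^\infty(B(0,1))$ with $\int\rho\,p=p(0)$ for all $p\in\PP_q$. Set $\rho_\delta=\delta^{-N}\rho(\cdot/\delta)$ and $u_\delta=u*\rho_\delta$, and let $T_{x,\delta}$ be the Taylor polynomial of degree $q$ of $u_\delta$ at $x$. We define
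$$\theta(x,\delta)=\frac{\sigma(B(x,\delta))}{\delta^N},\qquad P(x,\delta)=\sum_{j\geq0}2^{-j}\theta(x,2^j\delta),$$
$$A_i(x,\delta)=\delta^{i-q}|\nabla^iu_\delta(x)|\quad(0\leq i\leq q),\qquad D=A_q+P.$$
From now on the scale in $u_\delta$, $P$, $A_i$ and $D$ is one of the numbers $1,\frac12,\frac14,\dots$, and the corresponding limits and suprema are taken along this sequence. Observe that $\theta(x,\delta)\gtrsim1$ for $x\in X$ and $\delta\leq1$, and that
\begin{gather}
P(x,\delta/2)=\tfrac12P(x,\delta)+\theta(x,\delta/2)\lesssim P(x,\delta),\label{recP}\\
\int\Big(1+\frac{|x-z|}\delta\Big)^{-N-1}d\sigma(z)\approx\delta^NP(x,\delta).\label{poisson}
\end{gather}

\begin{lemma}\label{taylor}
Let $K\geq1$, $x\in\R^N$ and $0\leq i\leq q$. With constants depending on $K$:
\begin{itemize}
\item[(a)] $\int_{B(x,K\delta)}|u-T_{x,\delta}|\lesssim\delta^{N+q}P(x,\delta)$.
\item[(b)] $|\nabla^iu_\delta(y)-\nabla^iT_{x,\delta}(y)|\lesssim\delta^{q-i}P(x,\delta)$ if $|y-x|\leq K\delta$.
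\item[(c)] $|\nabla^iu_{\delta/2}(x)-\nabla^iu_\delta(x)|\lesssim\delta^{q-i}P(x,\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\nabla^{r+1}\Phi*\rho_\delta(y)|\lesssim(\delta+|y|)^{-N-1}$. So \eqref{poisson} gives $|\nabla^{q+1}u_\delta|\lesssim\delta^{-1}P(x,\delta)$ on $B(x,K\delta)$, and (b) follows from Taylor's formula.

The kernel $k_\alpha=\partial^\alpha\Phi-\partial^\alpha\Phi*\rho$ is locally integrable. By \eqref{kernel} and the moment conditions on $\rho$, $|k_\alpha(y)|\lesssim|y|^{-N-1}$ for $|y|\geq2$. Convolution with $\rho_\delta$ fixes the polynomial $\partial^\alpha\Phi^{(1)}$, and hence
$$u-u_\delta=\delta^{q-N}\sum_\alpha k_\alpha(\cdot/\delta)*\mu_\alpha.$$
By Fubini and \eqref{poisson}, $\int_{B(x,K\delta)}|u-u_\delta|\lesssim\delta^{N+q}P(x,\delta)$. Together with (b) this proves (a).

By (a) and \eqref{recP}, the mean of $|T_{x,\delta}-T_{x,\delta/2}|$ on $B(x,\delta)$ is at most $C\delta^qP(x,\delta)$. Since all norms on $\PP_q$ are equivalent, we get (c).
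\end{proof}

We will use two classical weak type inequalities. In the first one, $n=N$, $\Gamma=\R^N$ and $\KK$ is a component of $\nabla^r\Phi$. In the second one, $n=N-1$, $\Gamma$ is the graph of a $1$-Lipschitz function over a hyperplane and $\KK$ is a component of $\nabla^{r-1}\Phi$. For a finite complex measure $\nu$ in $\R^N$ put
$$\nu^*(y)=\sup_{t>0}\bigg(\Big|\int_{|y-z|>t}\KK(y-z)\,d\nu(z)\Big|+\frac{|\nu|(B(y,t))}{t^n}\bigg).$$
In both cases
\begin{equation}\label{weak}
\HH^n(\{y\in\Gamma:\nu^*(y)>\lambda\})\lesssim\|\nu\|/\lambda,\qquad\lambda>0.
\end{equation}
The first case is the Calder\'on--Zygmund theorem. The second holds for every smooth odd kernel homogeneous of degree $1-N$, and rests on \cite{CMM}. See \cite[Chapter 20]{Mt} and \cite[Chapter 2]{To}.

\begin{lemma}\label{lemweak}
Let $\lambda>0$.
\begin{itemize}
\item[(a)] $|\{x\in\R^N:\sup_\delta D(x,\delta)>\lambda\}|\lesssim\|\sigma\|/\lambda$.
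\item[(b)] If $\Gamma$ is a $1$-Lipschitz graph, then for all $x$ and $\delta$,
$$\HH^{N-1}\Big(\Big\{y\in\Gamma\cap B(x,6\delta):\sup_{t\leq\delta}|\nabla^{q-1}(u_t-u_\delta)(y)|>\lambda\Big\}\Big)\lesssim\frac{\delta^NP(x,\delta)}\lambda.$$
\end{itemize}
\end{lemma}

\begin{proof}
In both of the above settings, $|\KK*\rho_t(y)-\KK(y)\mathbf 1_{\{|y|>t\}}|\lesssim t(t+|y|)^{-n-1}$. Thus $|\KK*\rho_t*\nu|\lesssim\nu^*$. As $P$ is bounded by a multiple of the Hardy--Littlewood maximal function of $\sigma$, we obtain (a).

For (b), split each $\mu_\alpha$ into its parts inside and outside $B(x,10\delta)$. The first moments of $\rho$ vanish. So for $y\in B(x,6\delta)$, $z\notin B(x,10\delta)$ and $t\leq\delta$,
$$|\KK*\rho_t(y-z)-\KK(y-z)|\lesssim\delta^2|x-z|^{-N-1}.$$
Hence the outer parts contribute at most $C_1\delta P(x,\delta)$ to the supremum. If $\lambda>2C_1\delta P(x,\delta)$ we apply \eqref{weak} to the inner parts, whose mass is at most $C\delta^NP(x,\delta)$. Otherwise we just use $\HH^{N-1}(\Gamma\cap B(x,6\delta))\lesssim\delta^{N-1}$.
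\end{proof}

The next lemma is a variant of the Poincar\'e--Perron theorem on recurrences.

\begin{lemma}\label{dominant}
Let $x\in X$, $0\leq i\leq q$ and $W=A_i+\dots+A_q$. At the point $x$, either
\begin{equation}\label{nondom}
\liminf_{\delta\to0}\frac{W+P}{\theta}<\infty,
\end{equation}
or there is $l\in\{i,\dots,q\}$ such that
\begin{equation}\label{dom}
(W-A_l)+P=o(A_l).
\end{equation}
\end{lemma}

\begin{proof}
A prime will denote evaluation at the scale $\delta/2$. By Lemma \ref{taylor}(c) and \eqref{recP},
\begin{equation}\label{system}
A_l'=2^{q-l}A_l+O(P),\qquad P'=\tfrac12P+\theta'.
\end{equation}
Assume that \eqref{nondom} fails, so that $\theta=o(W+P)$. Fix a small $\ve>0$. If $P\leq\ve W$ at some scale, then $W'\geq\frac34W$ and $P'\leq\frac23\ve W'+o(W'+P')$. So $P'\leq\ve W'$ if the scale is small enough. Therefore the inequality $P\leq\ve W$ holds at all small scales or fails at all small scales. In the latter case $\theta=o(P)$, and \eqref{system} forces $P\to0$, which contradicts $P\geq\theta\gtrsim1$. We conclude that $P=o(W)$.

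For $i\leq l<q$ let $t_l=(A_i+\dots+A_l)/W$. Up to errors $o(W)$, passing to the next scale multiplies $A_i,\dots,A_l$ by at least $2^{q-l}$, and the other terms by factors between $1$ and $2^{q-l-1}$. Thus
$$t_l'\geq\frac{2t_l}{1+t_l}-o(1).$$
The function $2t/(1+t)$ is increasing and exceeds $t$ on $(0,1)$. So if $\limsup t_l>c>0$, then $t_l\geq c$ at all small scales, and taking lower limits we find that $t_l\to1$. Hence each $t_l$ tends to $0$ or to $1$. Put $t_q=1$. The least $l$ with $t_l\to1$ satisfies \eqref{dom}.
\end{proof}

For $0\leq l\leq q$, we denote by $X_l$ the set of points of $X$ where \eqref{dom} holds with $W=A_0+\dots+A_q$. Near such a point, $u$ looks at every small scale like a homogeneous polynomial of degree $l$.

\section{Localization estimates}\label{secloc}

Put $M=N+2r+2$. A function $\psi\in C_c^\infty(B)$ is \emph{admissible} for the ball $B=B(a,\delta)$ if $\|\nabla^j\psi\|_\infty\leq\delta^{-j}$ for $0\leq j\leq M$. In this case, integrating by parts $q$ times we get the growth estimate
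\begin{equation}\label{growth}
|\langle Lg,\psi\rangle|\lesssim\delta^{N-q}\|\nabla^mg\|_{L^\infty(B)}.
\end{equation}
In particular, for every set $E$ and every $p\in\PP_r$,
\begin{equation}\label{upper}
\gamma_L(E,B;p)\lesssim\delta^{N-q}\sup_B|p|.
\end{equation}
The rest of the section derives from the following standard form of Vitushkin's localization. Its counterpart for the fractional heat equation is \cite[Theorem 3.1]{MP}.

\begin{theorem}\label{loc}
Let $\psi$ be admissible for $B=B(a,\delta)$, and let $g\in C^m(B)$ satisfy $\osc_B\nabla^mg\leq1$. Then $V=\Phi_\delta*(\psi Lg)$ belongs to $C^m(\R^N)$ and
$$|\nabla^jV(x)|\lesssim\delta^{m-j}\,(1+|x-a|/\delta)^r$$
for $j\leq m$ and all $x$. If $x\notin\frac32B$, the same holds for all $j\leq r$.
\end{theorem}

\begin{proof}
By scaling we may take $B=B(0,1)$. Subtracting from $g$ a polynomial of degree $m<r$, we may assume that $\|g\|_{C^m(B)}\lesssim1$. By Leibniz's rule,
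$$\psi Lg=L(\psi g)+\sum_{|\beta|<r}\partial^\beta(\psi_\beta\,g),$$
where $\psi_\beta$ is a linear combination of derivatives of $\psi$ of order $r-|\beta|$. So $V=\psi g+\sum\partial^\beta\Phi*(\psi_\beta g)$, and $\|\psi_\beta g\|_{C^m}\lesssim1$. Now use \eqref{kernel}, letting the derivatives fall on $\psi_\beta g$ for the first assertion and on the kernel for the second.
\end{proof}

\begin{coro}\label{mono}
If $B'\subset B$ are balls of radii $\delta'$ and $\delta$, then
$$\gamma_L(E,B';p)\lesssim(\delta/\delta')^r\,\gamma_L(E,B;p).$$
\end{coro}

\begin{proof}
Let $g$ be a competitor for $(E,B')$. Apply Theorem \ref{loc} in $2B'$, with a cutoff equal to $1$ on $B'$. We get a function $V$ with $LV=Lg$ and $|\nabla^mV|\lesssim(\delta/\delta')^r$ on $2B$.
\end{proof}

Next we dualize. Let $u$ be as in \eqref{defu}. If $B$ has radius $\delta$ and $w\in L^1(2B)$ solves $Lw=0$ in $2B$, we set
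$$e(B,w)=|\mu|(2B)+\delta^{-q}\int_{2B}|u-w|.$$
For example, let $p$ be the Taylor polynomial of $u_\delta$ at $x$ of degree $n$, where $-1\leq n<q$ and $p=0$ if $n=-1$. Then Lemma \ref{taylor}(a) gives, for each fixed $K\geq1$,
\begin{equation}\label{etaylor}
e(B(x,K\delta),p)\lesssim\delta^N(A_{n+1}+\dots+A_q+P)(x,\delta).
\end{equation}

\begin{lemma}\label{dual}
If $\psi$ is admissible for $B$, $g\in C^\infty(B)$ and $Lw=0$ in $2B$, then
$$\Big|\int\psi\,(u-w)\,Lg\Big|\lesssim e(B,w)\,\osc_B\nabla^mg.$$
\end{lemma}

\begin{proof}
Assume that the oscillation is at most $1$, and let $V\in C^\infty$ be as in Theorem \ref{loc}. Take a standard cutoff $\chi\in C_c^\infty(2B)$ equal to $1$ on $\frac32B$. Then $|\nabla^m(\chi V)|\lesssim1$, and $L(\chi V)=\psi Lg+R$ with $|R|\lesssim\delta^{-q}\mathbf 1_{2B}$. It remains to note that
$$\int(u-w)\,L(\chi V)=(-1)^q\sum_\alpha\int\partial^\alpha(\chi V)\,d\mu_\alpha.\qedhere$$
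\end{proof}

\begin{lemma}\label{capbound}
Suppose that $u=0$ in $X^c$. If $g$ is a competitor for $(X^c,B)$, $\psi$ is admissible for $2B$ and $Lw=0$ in $4B$, then $|\langle Lg,\psi w\rangle|\lesssim e(2B,w)$. In particular,
$$\gamma_L(X^c,B;p)\lesssim e(2B,p)\qquad\text{for }p\in\PP_{r-1}.$$
\end{lemma}

\begin{proof}
Choose $1<t<2$ with $\supp\psi\subset tB$. For small $\ve$, the mollification $g_\ve$ is defined on $tB$ and $Lg_\ve$ is supported in $X^c$, so that $u\,Lg_\ve=0$. Apply Lemma \ref{dual} in $tB$ and let $\ve\to0$. For the last assertion take $w=p$ and a cutoff equal to $1$ on $B$.
\end{proof}

\section{Growth and content for the distribution $u\,Lf$}\label{secgrowth}

Let $\Lambda$ be a continuous linear functional on $C_c^m(\R^N)$ that vanishes on $h(X)$. As a distribution, it is supported on $X$. Take a ball $B_0\supset X$ and $\chi\in C^\infty_c(B_0)$ equal to $1$ near $X$. If $p$ is the Taylor polynomial of degree $m-1$ of $g$ at the center of $B_0$, then $\Lambda(g)=\Lambda(\chi(g-p))$. Hence $|\Lambda(g)|\leq C\|\nabla^mg\|_{L^\infty(B_0)}$. By the Hahn--Banach and Riesz theorems,
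$$\Lambda=(-1)^r\sum_{|\alpha|=m}\partial^\alpha\mu_\alpha$$
for some complex measures $\mu_\alpha$ with compact support. Define $u$ by \eqref{defu}. For $y\notin X$ the function $\Phi(y-\cdot)$ is a solution near $X$. It follows that
\begin{equation}\label{repr}
u=0\ \text{ in }X^c,\qquad \Lambda(g)=\int u\,Lg\quad\text{for }g\in C_c^\infty(\R^N).
\end{equation}

Fix $f\in C_c^m(\R^N)$ and a nondecreasing function $\omega\geq\omega_f$ with $\omega(0+)=0$. Let $f_\ve=f*\ve^{-N}\vphi(\cdot/\ve)$. By Lemma \ref{dual}, applied to $f_\ve-f_{\ve'}$ with $w=0$, the limit
$$I(\psi)=\lim_{\ve\to0}\int\psi\,u\,Lf_\ve$$
exists for all $\psi\in C_c^\infty(\R^N)$. This is our definition of the product $u\,Lf$. By \eqref{repr}, $I(\psi)=\Lambda(f)$ whenever $\psi=1$ on $X$. By Lemma \ref{dual} again, if $\psi$ is admissible for a ball $B$ of radius $\delta$ and $Lw=0$ in $2B$, then
\begin{equation}\label{G}
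|I(\psi)-\langle Lf,\psi w\rangle|\lesssim\omega_f(\delta)\,e(B,w).
\end{equation}
For $\delta=1,\frac12,\frac14,\dots$, we measure the growth of $I$ by
$$\tau(x,\delta)=\sup\{|I(\psi)|:\psi\text{ is admissible for }B(x,10\delta)\}.$$
Since $\omega_f$ is subadditive, \eqref{G} with $w=0$ and \eqref{etaylor} give
\begin{equation}\label{trivial}
\tau(x,\delta)\lesssim\omega(\delta)\,\delta^N(A_0+\dots+A_q+P)(x,\delta).
\end{equation}
This section is devoted to showing that \eqref{trivial} has to be improved only on the sets $X_0,\dots,X_d$.

\begin{theorem}\label{core}
Suppose that
\begin{align}
&\liminf_{\delta\to0}\frac{\tau(x,\delta)}{\sigma(B(x,\delta))}=0&&\text{for each }x\in X_0,\label{h1}\\
&\tau(x,\delta)=O\big(\omega(\delta)\,\delta^N(A_{q-1}+A_q+P)(x,\delta)\big)&&\text{for each }x\in\textstyle\bigcup_{1\leq l\leq d}X_l.\label{h2}
\end{align}
Then $\Lambda(f)=0$.
\end{theorem}

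For the proof we introduce the content
$$\MM(S)=\inf\Big\{\sum_i\tau(x_i,\delta_i):S\subset\bigcup_iB(x_i,5\delta_i)\Big\},$$
where the coverings are at most countable. It is monotone and countably subadditive. The next three lemmas provide three kinds of null sets.

\begin{lemma}\label{null1}
Let $S$ be the set of $x\in X$ with $\liminf_{\delta\to0}\tau(x,\delta)/\sigma(B(x,\delta))=0$. Then $\MM(S)=0$.
\end{lemma}

\begin{proof}
Given $\ve>0$, Besicovitch's theorem covers $S$ by balls $B(x_i,\delta_i)$ with bounded overlap such that $\tau(x_i,\delta_i)\leq\ve\,\sigma(B(x_i,\delta_i))$. So $\MM(S)\lesssim\ve\|\sigma\|$.
\end{proof}

\begin{lemma}\label{null2}
Let $S\subset X$ be such that
$$\MM(S\cap B(x,5\delta))=O\big(\omega(\delta)\,\delta^ND(x,\delta)\big)\qquad\text{for each }x\in S.$$
Then $\MM(S)=0$.
\end{lemma}

\begin{proof}
Splitting $S$ into countably many pieces, we may assume that the estimate holds with one constant for all $x\in S$ and $\delta\leq\delta_*$. By Lemma \ref{taylor}(b),(c), \eqref{recP} and \eqref{poisson},
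\begin{equation}\label{harnack}
D(x,\delta/2)\lesssim D(x,\delta),\qquad D(y,\delta)\approx D(x,\delta)\quad\text{if }|x-y|\leq\delta.
\end{equation}
Fix scales $b<a\leq\delta_*$ and put $\lambda=\sup_{x\in X}D(x,a)\in(0,\infty)$. For $x\in S$, let $\delta(x)$ be the largest scale in $[b,a]$ with $D(x,\delta)>\lambda$. If there is none, let $\delta(x)=b$. In both cases $D(x,\delta(x))\lesssim\lambda$.

Select disjoint balls $B(x_i,\delta(x_i))$, $x_i\in S$, whose dilates by $5$ cover $S$. All of them lie in $U$. By \eqref{harnack}, those of radius greater than $b$ lie in the set $\{\sup_\delta D(\cdot,\delta)>c\lambda\}$. Thus, by Lemma \ref{lemweak}(a),
$$\MM(S)\lesssim\lambda\sum_i\omega(\delta(x_i))\,\delta(x_i)^N\lesssim\omega(a)\,\|\sigma\|+\omega(b)\,\lambda\,|U|.$$
Since $\lambda$ does not depend on $b$, we can let $b\to0$ and then $a\to0$.
\end{proof}

\begin{lemma}\label{null3}
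Let $1\leq l\leq q-1$, and let $S$ be the set of $x\in X_l$ at which
$$D=o(A_{q-1})\qquad\text{and}\qquad\tau=O(\omega(\delta)\,\delta^NA_{q-1}).$$
Then $\MM(S)=0$.
\end{lemma}

\begin{proof}
Write $F(x,\delta)=\nabla^lu_\delta(x)$ and $G(x,\delta)=\nabla^{q-1}u_\delta(x)$, so that $|F|=\delta^{q-l}A_l$ and $|G|=\delta A_{q-1}$. We fix a small constant $\eta>0$, and then $\ve>0$ much smaller than $\eta$. Splitting $S$ into countably many pieces, we may assume that for all $x\in S$ and $\delta\leq\delta_*$,
\begin{equation}\label{unif}
P+\sum_{i\neq l}A_i\leq\ve A_l,\qquad\delta D\leq\ve|G|,\qquad\tau\leq C_*\,\omega(\delta)\,\delta^{N-1}|G|.
\end{equation}
Fix $x_0\in S$ and a scale $a\leq\delta_*$, and put $S'=S\cap B(x_0,5a)$. By Lemma \ref{null2}, it is enough to prove that
\begin{equation}\label{goal}
\MM(S')\lesssim C_*\,\omega(a)\,a^NP(x_0,a).
\end{equation}
By Lemma \ref{taylor}(b) and \eqref{unif}, for $x\in S$, $\delta\leq\delta_*$ and $|y-x|\leq10\delta$ we have
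\begin{gather}
|G(y,\delta)-G(x,\delta)|\lesssim\ve|G(x,\delta)|,\qquad|F(y,\delta)-F(x,\delta)|\lesssim\ve|F(x,\delta)|,\label{slow}\\
|\nabla^{l-1}u_\delta(y)-F(x,\delta)(y-x)|\lesssim\ve\,\delta\,|F(x,\delta)|.\label{linear}
\end{gather}
In \eqref{linear} we regard $F(x,\delta)$ as the differential of $\nabla^{l-1}u_\delta$ at $x$.

\medskip
\noindent\emph{Step 1: stopping time.} Put $F_0=F(x_0,a)$ and $G_0=G(x_0,a)$. They are nonzero by \eqref{unif}. Fix a scale $b<a$. For $x\in S'$, let $\delta(x)$ be the largest scale in $[b,a]$ such that
\begin{equation}\label{stop}
|G(x,\delta)-G_0|>\eta|G_0|.
\end{equation}
If there is none, let $\delta(x)=b$. By \eqref{slow}, $\delta(x)<a$. We claim that
\begin{equation}\label{close}
|G(x,\delta)-G_0|\leq2\eta|G_0|,\qquad|F(x,\delta)-F_0|\leq2\eta|F_0|\qquad\text{for }\delta(x)\leq\delta\leq a.
\end{equation}
The first inequality is clear for $\delta>\delta(x)$. It extends to $\delta=\delta(x)$ because $|G(x,\delta)-G(x,2\delta)|\lesssim\ve|G(x,2\delta)|$, by Lemma \ref{taylor}(c) and \eqref{unif}. If $l=q-1$ the two inequalities coincide. If $l<q-1$, we use that $tP(x,t)\lesssim|G_0|$ for $\delta(x)\leq t\leq a$, and sum over the scales:
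$$|F(x,\delta)-F(x,a)|\lesssim\sum_{\delta<t\leq a}t^{q-l}P(x,t)\lesssim a^{q-l-1}|G_0|=a^{q-l}A_{q-1}(x_0,a)\leq\ve|F_0|.$$
Together with \eqref{slow}, this proves the claim.

\medskip
\noindent\emph{Step 2: a Lipschitz graph.} Select finitely many disjoint balls $B_i=B(x_i,\delta_i)$, $i\geq1$, with $x_i\in S'$ and $\delta_i=\delta(x_i)$, such that the balls $5B_i$ cover $S'$. Let $x\neq y$ be two of the centers, and let $\delta$ be the largest scale not exceeding $\min(|x-y|,a)$. Then $\delta\geq\max(\delta(x),\delta(y))$ and $\delta\leq|x-y|\leq10\delta$. By \eqref{unif} at $y$, we have $|\nabla^{l-1}u_\delta(y)|\leq\ve\delta|F(y,\delta)|$. So \eqref{linear} and \eqref{close} yield
$$|F_0(y-x)|\lesssim\eta\,|F_0|\,|y-x|.$$
Among the real and imaginary parts of the components of the linear map $F_0$, choose one with the largest norm. This gives a unit vector $v\in\R^N$ such that $|F_0|\,|v\cdot z|\lesssim|F_0z|$ for all $z\in\R^N$. If $\eta$ is small enough, we deduce that $|v\cdot(y-x)|\leq\frac12|y-x|$. By the Lipschitz extension theorem, all the centers lie on the graph $\Gamma$ of a $1$-Lipschitz function over $v^\perp$.

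\medskip
\noindent\emph{Step 3: summation.} The balls $B_i$ are contained in $B(x_0,6a)$, and $\HH^{N-1}(\Gamma\cap B_i)\approx\delta_i^{N-1}$. Hence $\sum_i\delta_i^{N-1}\lesssim a^{N-1}$. If $\delta_i>b$, then \eqref{stop} holds at $(x_i,\delta_i)$. By \eqref{slow} and \eqref{close}, this implies
$$|G(y,\delta_i)-G(y,a)|>\tfrac12\eta|G_0|\qquad\text{for all }y\in B_i.$$
So Lemma \ref{lemweak}(b) gives $|G_0|\sum_{\delta_i>b}\delta_i^{N-1}\lesssim a^NP(x_0,a)$. Using \eqref{unif} and \eqref{close} once more,
$$\MM(S')\leq\sum_i\tau(x_i,\delta_i)\lesssim C_*\,\omega(a)\,a^NP(x_0,a)+C_*\,\omega(b)\,a^{N-1}|G_0|.$$
Letting $b\to0$ we obtain \eqref{goal}.
\end{proof}

We also need the partition of unity of Harvey and Polking \cite[Lemma 3.1]{HP}, in the following form. Given finitely many balls $B_i$, there are functions $\psi_i$ such that $c\psi_i$ is admissible for $2B_i$ and $\sum\psi_i=1$ on $\bigcup B_i$. The constant $c>0$ depends only on $N$ and $M$.

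\begin{proof}[Proof of Theorem \ref{core}]
Let $x\in X$. We check that one of the following holds at $x$:
\begin{itemize}
\item[(i)] $\liminf\tau/\sigma(B(x,\delta))=0$;
\item[(ii)] $\tau=O(\omega(\delta)\delta^ND)$;
\item[(iii)] $x$ belongs to one of the sets of Lemma \ref{null3}.
\end{itemize}
If $x\in X_0$, then (i) is assumed. If $x\notin X_0\cup\dots\cup X_d$, we use \eqref{trivial} and Lemma \ref{dominant} with $i=0$. The alternative \eqref{nondom} gives (i), and \eqref{dom} with $l=q$ gives (ii). The only other possibility is \eqref{dom} with $l=q-1\geq1$, which gives (iii). If $x\in X_1\cup\dots\cup X_d$, we use \eqref{h2} and Lemma \ref{dominant} with $i=q-1$, and the same three alternatives give (i), (ii) and (iii).

Since $\MM(B(x,5\delta))\leq\tau(x,\delta)$, Lemma \ref{null2} applies to the set where (ii) holds. Together with Lemmas \ref{null1} and \ref{null3}, this shows that $\MM(X)=0$. Given $\ve>0$, by compactness we can cover $X$ by finitely many balls $B(x_i,5\delta_i)$ with $\sum\tau(x_i,\delta_i)<\ve$. For the associated partition of unity,
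$$|\Lambda(f)|=\Big|\sum_iI(\psi_i)\Big|\lesssim\sum_i\tau(x_i,\delta_i)<\ve.\qedhere$$
\end{proof}

\section{Capacities and approximation}\label{seccap}

\begin{theorem}\label{main}
Let $X\subset\R^N$ be compact and $f\in C_c^m(\R^N)$. The following are equivalent:
\begin{itemize}
\item[(a)] $f\in h(X)$.
\item[(b)] For every ball $B$ of radius $\delta$ and every $p\in\PP_d$,
$$|\langle Lf,\vphi_B\,p\rangle|\lesssim\omega_f(\delta)\,\gamma_L(X^c,B;p).$$
\item[(c)] There are $k\geq1$ and a nondecreasing function $\omega_0$ with $\omega_0(0+)=0$ such that, for every ball $B$ of radius $\delta\leq1$ and every $p\in\PP_d$,
$$|\langle Lf,\vphi_B\,p\rangle|\leq\omega_0(\delta)\,\gamma_L(X^c,kB;p).$$
\end{itemize}
\end{theorem}

Criteria with a single test function go back to Paramonov \cite{P95}. To pass from $\vphi$ to all admissible functions we use a local reproducing formula, in the spirit of \cite{Ry}.

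\begin{lemma}\label{alltest}
Assume (c). If $\psi$ is admissible for a ball $B$ of radius $\delta\leq1$ and $p\in\PP_d$, then
$$|\langle Lf,\psi\,p\rangle|\lesssim\omega_0(\delta)\,\gamma_L(X^c,3kB;p).$$
\end{lemma}

\begin{proof}
For $j\geq1$ let $\delta_j=2^{-j}\delta$, and let $S_j$ be convolution with $\delta_j^{-N}\vphi(\cdot/\delta_j)$. Define $\psi_0=\psi$ and $\psi_j=\psi_{j-1}-S_j\psi_{j-1}$. These functions are supported in $2B$. For any test function $v$,
$$\|\nabla^i(v-S_jv)\|_\infty\leq\min\big(2\|\nabla^iv\|_\infty,\ C\delta_j\|\nabla^{i+1}v\|_\infty\big).$$
Use the second bound in the last $M-i$ steps of the recursion and the first bound in the others. This gives $\|\nabla^i\psi_j\|_\infty\lesssim\delta^{-i}2^{j(1+i-M)}$ for $i\leq r$. Therefore
$$\psi=\sum_{j\geq1}S_j\psi_{j-1}=\sum_{j\geq1}\delta_j^{-N}\int_{2B}\psi_{j-1}(a)\,\vphi_{B(a,\delta_j)}\,da,$$
with convergence in $C^r$. For $a\in2B$ we have $B(a,k\delta_j)\subset3kB$. So by (c) and Corollary \ref{mono},
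$$|\langle Lf,\psi\,p\rangle|\lesssim\sum_{j\geq1}2^{j(N+1-M+r)}\,\omega_0(\delta)\,\gamma_L(X^c,3kB;p),$$
and the series converges by the choice of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ be admissible for $B$. If $g\in C^m_c(\R^N)$ and $Lg$ is supported in a set $E$, then Theorem \ref{loc} and \eqref{defcap} give
\begin{equation}\label{nec}
|\langle Lg,\psi\,p\rangle|\lesssim\gamma_L(E,B;p)\,\osc_B\nabla^mg.
\end{equation}
By passing to the limit, \eqref{nec} holds with $E=X^c$ for all $g\in h(X)$. So (a) implies (b), and (b) obviously implies (c).

Assume (c). By the Hahn--Banach theorem, it suffices to show that $\Lambda(f)=0$ for every $\Lambda$ as in Section \ref{secgrowth}. We verify the hypotheses of Theorem \ref{core} with $\omega(\delta)=\omega_f(\delta)+\omega_0(10\delta)$. Let $x\in X$, let $\delta$ be a small scale, and put $B=B(x,10\delta)$ and $B^*=3kB$. Let $\psi$ be admissible for $B$.

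\medskip
\noindent\emph{Proof of \eqref{h2}.} We may suppose that $d=q-2\geq1$. Let $p$ be the Taylor polynomial of degree $d$ of $u_\delta$ at $x$. By \eqref{G}, Lemma \ref{alltest} and Lemma \ref{capbound},
$$|I(\psi)|\lesssim\omega(\delta)\big(e(B,p)+\gamma_L(X^c,B^*;p)\big)\lesssim\omega(\delta)\,e(2B^*,p).$$
Now \eqref{h2} follows from \eqref{etaylor}.

\medskip
\noindent\emph{Proof of \eqref{h1}.} Let $x\in X_0$ and $c=u_\delta(x)\neq0$. The function
$$w=u-\sum_\alpha\partial^\alpha\Phi_\delta*(\mathbf 1_{4B^*}\mu_\alpha)$$
solves $Lw=0$ in $4B^*$, and $\int_{4B^*}|u-w|\lesssim\delta^q|\mu|(4B^*)$ by \eqref{kernel}. Hence
\begin{equation}\label{ew}
e(B,w)+e(2B^*,w)\lesssim|\mu|(4B^*).
\end{equation}
Moreover, by Lemma \ref{taylor}(a) and the definition of $X_0$,
$$\int_{4B^*}|w-c|\lesssim\delta^{N+q}(A_1+\dots+A_q+P)(x,\delta)=o(\delta^N|c|).$$
The interior estimates for $L$ show that $\delta^j|\nabla^j(w-c)|=o(|c|)$ uniformly on $2B^*$, for $j\leq M$. Let $\chi\in C_c^\infty(2B^*)$ be a standard cutoff equal to $1$ on $B^*$. For small $\delta$, up to bounded factors, $\psi w/c$ is admissible for $B$ and $\chi c/w$ is admissible for $2B^*$.

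If $g$ is a competitor for $(X^c,B^*)$, then by Lemma \ref{capbound} and \eqref{ew},
$$|c|\,|\langle Lg,1\rangle|=|\langle Lg,(\chi c/w)\,w\rangle|\lesssim|\mu|(4B^*).$$
Thus $|c|\,\gamma_L(X^c,B^*;1)\lesssim|\mu|(4B^*)$, and Lemma \ref{alltest} with $p=1$ gives
$$|\langle Lf,\psi w\rangle|=|c|\,|\langle Lf,\psi w/c\rangle|\lesssim\omega(\delta)\,|\mu|(4B^*).$$
From this, \eqref{G} and \eqref{ew} we obtain $\tau(x,\delta)\lesssim\omega(\delta)\,\sigma(B(x,120k\delta))$. Finally,
$$\liminf_{\delta\to0}\frac{\sigma(B(x,120k\delta))}{\sigma(B(x,\delta))}<\infty.$$
Otherwise $\sigma(B(x,\delta))$ would decay faster than any power of $\delta$, whereas $\theta(x,\delta)\gtrsim1$. This proves \eqref{h1}.
\end{proof}

\begin{theorem}\label{class}
For a compact set $X\subset\R^N$ the following are equivalent:
\begin{itemize}
\item[(a)] $h(X)=H(X)$.
\item[(b)] $\gamma_L(\R^N\setminus X^\circ,B;p)\lesssim\gamma_L(X^c,2B;p)$ for all balls $B$ and all $p\in\PP_d$, with a constant depending only on $L$ and $m$.
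\item[(c)] There are $C,k\geq1$ such that $\gamma_L(\R^N\setminus X^\circ,B;p)\leq C\gamma_L(X^c,kB;p)$ for all balls $B$ of radius at most $1$ and all $p\in\PP_d$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (a), and let $g$ be a competitor for $(\R^N\setminus X^\circ,B)$. Take a standard cutoff $\psi\in C_c^\infty(2B)$ equal to $1$ on $B$. Theorem \ref{loc} provides $V\in C^m(\R^N)$ with $LV=Lg$ and $|\nabla^mV|\lesssim1$ on $2B$. Multiplying $V$ by a test function equal to $1$ near $X\cup\overline{2B}$, we get a function $f\in H(X)=h(X)$. So \eqref{nec} applies to $f$ with $E=X^c$, and
$$|\langle Lg,p\rangle|=|\langle Lf,\psi\,p\rangle|\lesssim\gamma_L(X^c,2B;p).$$
This proves (b), which implies (c). If (c) holds and $f\in H(X)$, then \eqref{nec} with $E=\R^N\setminus X^\circ$ shows that $f$ satisfies condition (c) of Theorem \ref{main}.
\end{proof}

\section{A sufficient condition in terms of Newtonian capacity}\label{secnewton}

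For $N\geq3$ and $E$ open, the Newtonian capacity $\capa(E)$ is the supremum of the masses of the positive measures $\kappa$ with compact support in $E$ and $\kappa*|x|^{2-N}\leq1$. The hypothesis of the next result does not involve $L$.

\begin{theorem}\label{newton}
Let $N\geq3$ and $q\geq2$. If
$$\limsup_{\delta\to0}\frac{\capa(B(x,\delta)\setminus X)}{\delta^{N-2}}>0\qquad\text{for each }x\in\partial X,$$
then $h(X)=H(X)$.
\end{theorem}

We need a lower bound for our capacities.

\begin{lemma}\label{lower}
Let $N\geq2$, $0\leq n\leq q-2$, and let $s\geq0$ be such that $|\nabla^i\Phi(y)|\lesssim|y|^{-s}$ for $|y|\leq3$ and $i\leq m+n$. Let $B$ be a ball of radius $\delta$. Suppose that $\kappa\geq0$ is a smooth function with compact support in $E\cap B$, with $\int\kappa=1$ and $\kappa*|y|^{-s}\leq K\delta^{-s}$. Then for every polynomial $p$,
\begin{equation}\label{low1}
\Big|\int\kappa\,\partial^\beta p\Big|\lesssim K\delta^{q-|\beta|-N}\gamma_L(E,B;p),\qquad|\beta|\leq n.
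\end{equation}
If $p\in\PP_n$, then also $\gamma_L(\R^N,B;p)\lesssim K\gamma_L(E,B;p)$.
\end{lemma}

\begin{proof}
The function $g=\partial^\beta\Phi_\delta*\kappa$ satisfies $Lg=\partial^\beta\kappa$, and $|\nabla^mg|\lesssim K\delta^{q-|\beta|-N}$ on $2B$. This gives \eqref{low1}. Next,
$$\sup_B|\partial^\beta p|\leq\Big|\int\kappa\,\partial^\beta p\Big|+2\delta\sup_B|\nabla\partial^\beta p|.$$
For $p\in\PP_n$, descending induction on $|\beta|$ yields $\sup_B|p|\lesssim K\delta^{q-N}\gamma_L(E,B;p)$. We conclude by \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{newton}]
Let $f\in H(X)$, and let $\Lambda$ be as in Section \ref{secgrowth}. If $x\in X^\circ$, then $\tau(x,\delta)=0$ for small $\delta$. By Theorem \ref{core}, it is therefore enough to prove that $X_l\cap\partial X=\emptyset$ for $l\leq q-2$.

Let $x\in\partial X$. By \eqref{kernel}, we may take $n=q-2$ and $s=N-2$ in Lemma \ref{lower}. By hypothesis, after normalizing and mollifying, there are $K<\infty$ and arbitrarily small scales $\delta$ for which the lemma applies to $E=X^c$ and $B=B(x,\delta)$. Let $p$ be the Taylor polynomial of degree $q-1$ of $u_\delta$ at $x$, and let $|\beta|=l$. From \eqref{low1}, Lemma \ref{capbound} and \eqref{etaylor} we get
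$$\Big|\int\kappa\,\partial^\beta p\Big|\lesssim K\delta^{q-l}(A_q+P).$$
On the other hand, $|\partial^\beta p-\partial^\beta u_\delta(x)|\lesssim\delta^{q-l}\sum_{i>l}A_i$ on $B$. Hence at these scales $A_l\lesssim(1+K)(P+\sum_{i>l}A_i)$, and so $x\notin X_l$.
\end{proof}

\begin{rem}
Let $N=2$, $L=\bar\partial^{\,r}$ and $q\geq2$. Then $\Phi=c\,\bar z^{\,r-1}/z$, and Lemma \ref{lower} applies with $n=q-2$ and $s=0$ to every ball that meets $X^c$. All other balls are contained in $X^\circ$. So Theorem \ref{class} gives $h(X)=H(X)$ for every compact set $X$. For $m=0$ this is the polyanalytic case of the theorem of Mazalov \cite{M08}.
\end{rem}

\section{Polynomials of lower degree are not enough}\label{secsharp}

Mazalov's example \cite{M12} shows that one capacity does not suffice in general. We now prove that the degree $d=q-2$ is needed for every operator.

\begin{propo}
Let $N\geq3$ and $q\geq3$. There are a compact set $X$ and a function $f\in H(X)\setminus h(X)$ such that condition (c) of Theorem \ref{class} and condition (c) of Theorem \ref{main} both hold for all $p\in\PP_{q-3}$.
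\end{propo}

\begin{proof}
Let $\Sigma=[0,1]^{N-1}\times\{0\}$ and $B_0=B(0,2N)$. Define $\ve_j$ by
$$\ve_j^{\,N-9/4}=2^{-j(N-1)},$$
so that $2^j\ve_j\to0$. The holes of generation $j$ are the balls of radius $\ve_j$ centered at the points of $\Sigma\cap2^{-j}\Z^N$. For a large integer $J$, let $X$ be the set obtained by removing from $\overline{B_0}$ all the holes of generations $j\geq J$. Their centers are dense in $\Sigma$, so $\Sigma\cap X^\circ=\emptyset$.

Let $\nu=\HH^{N-1}|_\Sigma$, and let $f$ be the product of $\partial_N^{q-2}\Phi*\nu$ and a test function equal to $1$ near $\overline{B_0}$. The derivatives of $\Phi$ of order at most $r-2$ are $O(|y|^{2-N})$ near the origin. Therefore $f\in C^m_c(\R^N)$, and $f\in H(X)$. Note that $f$ does not depend on $J$.

\medskip
\noindent\emph{The function $f$ is not in $h(X)$.} Let $p=x_N^{q-2}$, and let $\chi\in C_c^\infty(B_0)$ be equal to $1$ near the closure of the union of the holes. Then $|\langle Lf,\chi p\rangle|=(q-2)!$. Suppose that $g\in C_c^m(\R^N)$ and $Lg=0$ near $X$. Then finitely many holes cover $\overline{B_0}\cap\supp Lg$. Let $\psi_i$ be the Harvey--Polking partition for these holes. If $\psi_i$ corresponds to a hole of generation $j$, then $c\,\ve_j^{2-q}\psi_i\,p$ is admissible for the doubled hole. By \eqref{growth},
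$$|\langle Lg,\chi p\rangle|\lesssim\|\nabla^mg\|_\infty\sum_{j\geq J}2^{j(N-1)}\ve_j^{N-2}=\|\nabla^mg\|_\infty\sum_{j\geq J}\ve_j^{1/4}.$$
This inequality extends to all $g\in h(X)$. If $J$ is large enough, it fails for $f$.

\medskip
\noindent\emph{The capacitary conditions.} Let $B$ have radius $\delta\leq1$ and let $p\in\PP_{q-3}$. We show that
\begin{equation}\label{last}
\gamma_L(\R^N\setminus X^\circ,B;p)\lesssim\gamma_L(X^c,3B;p).
\end{equation}
By \eqref{nec}, this also gives the required condition on $f$.

Suppose first that $\overline{2B}\cap\Sigma=\emptyset$. Then $2B$ meets only finitely many of the removed holes. Let $X'$ be obtained by removing just these from $\overline{B_0}$. Theorem \ref{newton} gives $h(X')=H(X')$. Since $X'\cap2B=X\cap2B$, \eqref{last} follows from Theorem \ref{class}(b) for $X'$ and Corollary \ref{mono}.

Suppose now that $\overline{2B}$ meets $\Sigma$. For large $j$, the ball $3B$ contains at least $c(2^j\delta)^{N-1}$ holes of generation $j$. Let $\kappa$ be the average of the probability densities $\ve_j^{-N}\vphi_{B'}$ over these holes $B'$, and put $s=N-\frac52$. To estimate $\kappa*|y|^{-s}$ at a point, we separate the holes at distance $O(2^{-j})$ from it from the rest. Since $0<s<N-1$, we find that
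$$\kappa*|y|^{-s}\lesssim(2^j\delta)^{1-N}\ve_j^{-s}+\delta^{-s}=\delta^{1-N}\ve_j^{1/4}+\delta^{-s}\lesssim\delta^{-s}$$
if $j$ is large enough. By \eqref{kernel}, this value of $s$ is allowed in Lemma \ref{lower} with $n=q-3$. Hence $\gamma_L(\R^N,3B;p)\lesssim\gamma_L(X^c,3B;p)$, and \eqref{last} follows from Corollary \ref{mono}.
\end{proof}

\end{document}
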